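\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\s{{\mathfrak s}}
\def\ba{{\mathbf a}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}

\title{Newton polygons of hypersurfaces in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The space of smooth hypersurfaces of dimension $n$ and degree $d$ in characteristic $p$ is stratified by Newton polygons, and a count of lattice points predicts the codimension of each stratum. For $n\ge2$ we prove that every polygon of bounded predicted codimension occurs, provided $d$ is large and $p$ is large in terms of $d$, and that its stratum has the predicted codimension and closure. The proof rests on a codimension theorem for Newton strata in families of arbitrary weight with big monodromy.
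\end{abstract}

\maketitle

\section{Introduction and main results}

Let $X$ be a smooth projective hypersurface of dimension $n$ and degree $d$ over $\F=\overline{\F}_p$. Let $N$ be the rank of its primitive cohomology and put $r=\lfloor N/2\rfloor$. Frobenius acts on the primitive crystalline cohomology with slopes $\nu_1\le\dots\le\nu_N$. The \emph{Newton polygon} of $X$ is the convex piecewise linear function on $[0,N]$ with $\nu(k)=\nu_1+\dots+\nu_k$. The \emph{Hodge polygon} $\mu$ is built in the same way from the Hodge weights $\mu_1\le\dots\le\mu_N$, a list in which $i$ appears $h^{i,n-i}_{\rm prim}$ times.

\begin{definition}\label{admissible}
A polygon $\nu$ with slopes $\nu_1\le\dots\le\nu_N$ is called admissible if its vertices are lattice points, $\nu_k+\nu_{N+1-k}=n$ for all $k$, and $\nu\ge\mu$. Its expected codimension is
\[
\ell(\nu)=\sum_{k=1}^{r}\big\lceil\nu(k)-\mu(k)\big\rceil,
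\]
the number of lattice points $(k,y)$ with $1\le k\le r$ and $\mu(k)\le y<\nu(k)$.
\end{definition}

Newton polygons are admissible by Poincar\'e duality and Mazur's theorem \cite{Ma}. Let $S$ be the scheme of forms of degree $d$ in $n+2$ variables which define smooth hypersurfaces. We write $S_\nu\subset S_\F$ for the stratum where the Newton polygon equals $\nu$, and $S_{\ge\nu}$ for the set where it lies on or above $\nu$. The latter set is closed \cite[Theorem 2.3.1]{K79}.

One would like to know which admissible polygons occur, what the dimensions of the strata are, and what their closures are. For principally polarized abelian varieties these questions were answered by Oort \cite{Oo}. For hypersurfaces the subject goes back to Mazur \cite{Ma} and Koblitz \cite{Ko}, and Illusie \cite{Il} proved that $S_\mu$ is dense. The first question is called the Newton strata realization problem in \cite[Question 1.3]{BGHM}, where it is approached by explicit computation. We answer all three questions in a stable range.

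\begin{theorem}\label{main1}
Let $n\ge2$ and $m\ge0$. There is a number $d_0(n,m)$ such that for every $d\ge d_0(n,m)$ the following holds for all but finitely many $p$.
\begin{itemize}
\item[(i)] Every admissible polygon $\nu$ with $\ell(\nu)\le m$ is the Newton polygon of a smooth hypersurface of dimension $n$ and degree $d$ over $\F$.
\item[(ii)] For such $\nu$ the stratum $S_\nu$ has pure codimension $\ell(\nu)$, and its closure is $S_{\ge\nu}$.
\item[(iii)] All other strata have codimension greater than $m$.
\end{itemize}
\end{theorem}

For example, take surfaces of large degree. A polygon close to $\mu$ is then determined by its slopes in the open interval $(0,1)$. Writing multiplicities as exponents, the complete list of strata of codimension one to four is
\[
\begin{array}{ll}
\text{codimension }1: & (\tfrac12)^2,\\[3pt]
\text{codimension }2: & (\tfrac13)^3,\quad(\tfrac23)^3,\\[3pt]
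\text{codimension }3: & (\tfrac14)^4,\quad(\tfrac12)^4,\quad(\tfrac34)^4,\\[3pt]
\text{codimension }4: & (\tfrac15)^5,\quad(\tfrac13)^3(\tfrac12)^2,\quad(\tfrac12)^2(\tfrac23)^3,\quad(\tfrac45)^5.
\end{array}
\]

Our second result is not confined to a stable range, nor to hypersurfaces. Let $R\subset\C$ be the ring of integers of a number field with finitely many primes inverted. Let $S$ now be any smooth quasi-projective $R$-scheme with geometrically irreducible fibres, and let $X\to S$ be a smooth projective family with geometrically connected fibres of dimension at least $n$. We consider its primitive cohomology $H$ in degree $n$, with the polarization form $Q$. The symbols $N$, $r$, $\mu$, $\ell(\nu)$ keep their meaning, and so do $S_\nu$ and $S_{\ge\nu}$ once a homomorphism $R\to\F$ is chosen.

Let $G$ be ${\rm Sp}(Q)$ for odd $n$ and ${\rm SO}(Q)$ for even $n$. The family has \emph{big monodromy} if the Lie algebra of $G$ is simple over $\C$ and $G$ is the identity component of the Zariski closure of the monodromy group. A point of $S(\C)$ is \emph{Hodge generic} if its Mumford--Tate group contains $G$. When the monodromy is big, a very general point is Hodge generic \cite[Proposition 7.5]{De}. Finally we define the non-negative integer
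\[
\delta(\nu)=\begin{cases}0&\text{if $n$ is odd,}\\ \nu(r)-\mu(r)&\text{if $n$ is even.}\end{cases}
\]

\begin{theorem}\label{main2}
Suppose that the family has big monodromy and that the differential of its period map has constant rank $\tau$ on $S(\C)$. There is a closed subset $\Sigma\subset S$, with no Hodge generic point in $\Sigma(\C)$, such that the following holds for every $R\to\F$ with $p$ sufficiently large. If $Z$ is an irreducible component of a stratum $S_\nu$ with $Z\not\subset\Sigma$ and $\codim Z<\tau$, then $\delta(\nu)\le2$ and
\[
\ell(\nu)-\delta(\nu)\;\le\;\codim Z\;\le\;\ell(\nu).
\]
In particular $\codim Z=\ell(\nu)$ if $n$ is odd or if $\nu(r)=\mu(r)$.
\end{theorem}

The rank hypothesis can always be met by shrinking $S$. When the period map is an immersion, the condition $\codim Z<\tau$ only says that $Z$ is not a point. Some ambiguity in even weight is to be expected: on an orthogonal Shimura variety with $N$ even, the dimension of the supersingular locus depends on a quadratic character of $p$, see \cite{HP}.

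For quintic threefolds the Hodge numbers are $1,101,101,1$ and $\tau=101$. Outside $\Sigma$, every component of a stratum along which the threefold varies in moduli therefore has exactly $101-\ell(\nu)$ moduli. The supersingular polygon, all of whose slopes equal $n/2$, has $\ell(\nu)=2754$ in this case. More generally we obtain the following.

\begin{corollary}\label{supersingular}
Consider hypersurfaces with $n\ge2$ and $d\ge5$. For all large $p$ there are, up to projective equivalence, only finitely many supersingular hypersurfaces outside $\Sigma$.
\end{corollary}

Our results do not give explicit values for $d_0$ or for the excluded primes. They leave open the realization of polygons outside the stable range, and Theorem~\ref{main2} does not describe components inside $\Sigma$ or of codimension at least $\tau$.

The closest earlier work is that of Urbanik and Yang \cite{UY}. They show that supersingular curves of large genus are isolated away from a closed set independent of $p$. They also study supersingular loci in subvarieties of orthogonal Shimura varieties, and partly answer a question of de Jong on one-parameter families of supersingular quintic surfaces \cite[Question 1.8]{UY}. By Corollary~\ref{supersingular}, all non-isotrivial families of this kind lie in $\Sigma$ when $p$ is large. The use of functional transcendence to control loci modulo large primes goes back to Urbanik \cite{Ur}, who treats ordinary loci of algebraic cycles. In weight greater than one, the strata defined by the height of a formal group were studied by Artin \cite{Ar} and by van der Geer and Katsura \cite{GK}. The lattice point count is that of Oort and Chai \cite{Oo,Ch}.

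In higher weight there is in general no ambient Shimura variety whose Newton strata could be intersected with $S$. In Section~\ref{sec:flag} we construct instead a horizontal flag along each stratum, whose position relative to the Hodge filtration is bounded by $\nu$. In Section~\ref{sec:codim} we apply the Ax--Schanuel theorem to the corresponding Schubert cell. A related passage from Frobenius slopes to subvarieties of a flag variety occurs in \cite{LV}. The codimension of our Schubert cell can be smaller than $\ell(\nu)-\delta(\nu)$, but in that case Griffiths transversality makes the intersection atypical, by the mechanism which Baldi, Klingler and Ullmo \cite{BKU} found for Hodge loci. In Section~\ref{sec:hyp} we show that for hypersurfaces the codimension of $\Sigma$ tends to infinity with $d$, and we exhibit one hypersurface whose polygon lies above all those in the stable range.

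\section{Construction of a horizontal flag}\label{sec:flag}

We work with a family as in Theorem~\ref{main2}. After inverting finitely many primes we may assume that $R$ is \'etale over $\Z[1/2]$, that the Hodge cohomology sheaves of $X/S$ are locally free, that the Hodge spectral sequence degenerates, and that hard Lefschetz holds over $R$. The primitive de Rham cohomology $H$ is then a vector bundle on $S$. It carries the Gauss--Manin connection $\nabla$, the perfect horizontal form $Q$, and the Hodge filtration, which satisfies $(F^i)^\perp=F^{n+1-i}$.

For a subspace $W$ of a fibre of $H$ we put
\[
t(W)=\sum_i i\,\dim\frac{W\cap F^i}{W\cap F^{i+1}}.
\]
Suppose the fibre has a basis adapted to $F$ whose $j$-th vector has weight $\mu_j$. Then $t(W)$ is the minimum of $\mu_I=\sum_{j\in I}\mu_j$ over the sets $I$ for which the Pl\"ucker coordinate of $W$ is non-zero. By a \emph{flag} we always mean a chain of isotropic subspaces $W_1\subset\dots\subset W_r$ with $\dim W_k=k$.

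\begin{proposition}\label{flag}
Let $Z\subset S_\F$ be an irreducible subvariety with generic Newton polygon $\nu$, and let $E$ be a separable closure of its function field. There is a flag in $H_E$ which is stable under $\nabla_\partial$ for every $\F$-derivation $\partial$ of $E$ and satisfies
\[
t(W_k)\ge\nu(k),\qquad k=1,\dots,r.
\]
\end{proposition}

Shrink $Z$ so that it is smooth and affine, has \'etale coordinates $z_i$, and has constant Newton polygon. Lift it to a smooth formal scheme over the Witt vectors of $\F$, and let $C$ be the completed strict henselization of the local ring at the generic point. This is a complete discrete valuation ring with uniformizer $p$ and residue field $E$. It carries the derivations $\partial/\partial z_i$ and a Frobenius lift $\sigma$ with $\sigma(z_i)=z_i^p$.

Primitive crystalline cohomology gives a free $C$-module $M$ with $M/pM=H_E$. It has a perfect form $Q$, commuting operators $\nabla_i$ and a $\sigma$-linear map $\varphi$ such that
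\begin{equation}\label{crystal}
\nabla_i\varphi=pz_i^{p-1}\varphi\nabla_i,\qquad Q(\varphi x,\varphi y)=p^n\sigma(Q(x,y)).
\end{equation}
We use three standard facts.
\begin{itemize}
\item[(a)] The $\nabla_i$ are nilpotent on $H_E$, see \cite[\S5]{K70}.
\item[(b)] The space $V=M[1/p]$ has an increasing filtration $V_{\le\lambda}$, stable under $\varphi$ and the $\nabla_i$, whose quotient $V_\lambda=V_{\le\lambda}/V_{<\lambda}$ has the single slope $\lambda$. See \cite[\S2.6]{K79} and \cite[Corollary 4.2]{Ke}.
\item[(c)] After extending scalars to the Witt vectors of $\overline E$, the subspace $F^i$ is the reduction of $\{x\in M:\varphi x\in p^iM\}$. This is Mazur's theorem \cite[Theorem 8.26]{BO}. Hence there is a basis $u_1,\dots,u_N$, whose reduction is adapted to $F$, such that the $p^{-\mu_j}\varphi u_j$ also form a basis.
\end{itemize}
Let $M_\lambda$ be the image of $M\cap V_{\le\lambda}$ in $V_\lambda$. By \eqref{crystal} we have $V_{<n/2}^\perp=V_{\le n/2}$, so $Q$ induces a perfect form on $M_{n/2}$.

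A \emph{valuation} on $V_\lambda$ is a function of the form $v(\sum c_je_j)=\min_j(\ord_p c_j+b_j)$, where $(e_j)$ is a basis and $b_j\in\Q$. We say that such a basis \emph{splits} $v$. The valuations in the next lemma are of the kind used by de Jong and Oort \cite{JO} to attach semimodules to Dieudonn\'e lattices.

\begin{lemma}\label{valuation}
Each $V_\lambda$ has a valuation with $v(\nabla_ix)\ge v(x)$ and $v(\varphi x)\ge v(x)+\lambda$ for all $x$. For $\lambda=n/2$ it can be chosen self-dual, meaning that $v(x)=\min_{y\ne0}(\ord_pQ(x,y)-v(y))$.
\end{lemma}

\begin{proof}
Write $\lambda=s/h$ in lowest terms and put $\psi=p^{-s}\varphi^h$. All slopes of $\psi$ are zero, so its powers are bounded. Thus $\psi$ preserves a lattice, and its determinant on this lattice is a unit. As $E$ is separably closed, the lattice has a basis fixed by $\psi$, see \cite[A.1.2]{Fo}. The fixed vectors therefore form a $\Q_{p^h}$-structure $V^0$ on $V_\lambda$, where $\Q_{p^h}$ is the unramified extension of degree $h$. For $x\in V^0$, equation~\eqref{crystal} gives $\nabla_ix=p^hz_i^{p^h-1}\psi\nabla_ix$, and hence $\nabla_ix=0$.

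The space $V^0$ is a module over the division algebra generated by $\Q_{p^h}$ and $\varphi$ with $\varphi^h=p^s$. So it is a direct sum of subspaces with bases $e,\varphi e,\dots,\varphi^{h-1}e$. On each summand choose $v(e)\in\Q$ and put $v(\varphi^je)=v(e)+j\lambda$. The valuation split by the union of these bases has the two required properties.

Let $\lambda=n/2$. By \eqref{crystal} the form $Q$ takes values in $\Q_{p^h}$ on $V^0$. If $n$ is even, then $h=1$. We choose the vectors $e$ mutually orthogonal and put $2v(e)=\ord_pQ(e,e)$. If $n$ is odd, then $h=2$ and $Q(x,\varphi y)$ is a non-degenerate skew-hermitian form on $V^0$. So some $e$ has $Q(e,\varphi e)\ne0$. The plane spanned by $e$ and $\varphi e$ is non-degenerate and its orthogonal complement is stable under $\varphi$. By induction $V^0$ is an orthogonal sum of such planes, and we put $2v(e)+\lambda=\ord_pQ(e,\varphi e)$. In both cases $v$ is self-dual.
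\end{proof}

Let $\overline M_\lambda^{\ge b}$ be the image of $\{x\in M_\lambda:v(x)\ge b\}$ in $\overline M_\lambda=M_\lambda/pM_\lambda$, and define $\overline M_\lambda^{>b}$ similarly. These subspaces form a finite filtration which is stable under the $\nabla_i$.

\begin{lemma}\label{split}
Let $(\bar x_j)$ be a basis of $\overline M_\lambda$ adapted to this filtration, with $\bar x_j$ in degree $b_j$. Choose lifts $x_j\in M_\lambda$ with $v(x_j)\ge b_j$. Then $(x_j)$ splits $v$ and $v(x_j)=b_j$. For $\lambda=n/2$ we have $(\overline M_\lambda^{>0})^\perp=\overline M_\lambda^{\ge0}$.
\end{lemma}

\begin{proof}
Suppose that $y=\sum c_jx_j$ has $v(y)>b=\min_j(\ord_pc_j+b_j)$. We may omit the terms with $\ord_pc_j+b_j>b$, and then rescale so that $\min_j\ord_pc_j=0$. The reduction of $y$ is now a non-zero combination of the $\bar x_j$ with $b_j=b$. It also lies in $\overline M_\lambda^{>b}$, which is impossible.

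For $\lambda=n/2$ let $(x_j^*)$ be the dual basis of $M_\lambda$. By self-duality it splits $v$, with $v(x_j^*)=-b_j$. Hence $\overline M_\lambda^{\ge0}$ is spanned by the reductions of the $x_j^*$ with $b_j\le0$, which gives the last claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{flag}]
The images of the modules $M\cap V_{\le\lambda}$ filter $H_E$ with quotients $\overline M_\lambda$. Refine this filtration by inserting the $\overline M_\lambda^{\ge b}$, and let $W'$ be the term corresponding to $\overline M_{n/2}^{>0}$. All terms are horizontal. By Lemma~\ref{split}, the subspace $W'$ is isotropic and $W'^\perp/W'=\overline M_{n/2}^{\ge0}/\overline M_{n/2}^{>0}$.

By (a), every non-zero horizontal subquotient of $H_E$ contains a horizontal line. So the part of the filtration inside $W'$ can be refined to a complete horizontal chain. To continue it to a flag, we need a horizontal isotropic line in every non-degenerate subquotient $W^\perp/W$ of dimension at least two. Take a horizontal line. If it is not isotropic, take a second one in its orthogonal complement. If neither is isotropic, they span a horizontal non-degenerate quadratic plane. This plane contains an isotropic vector $y\ne0$, as $E$ is separably closed and $p\ne2$. From $Q(\nabla_iy,y)=0$ we get $\nabla_iy\in Ey$, as required.

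Now fix $k\le r$. Put $\lambda=\nu_k$ and write $k=k_0+j$ with $k_0=\dim V_{<\lambda}$. The image of $W_k$ in $\overline M_\lambda$ lies between two consecutive terms of the filtration. So we can choose the basis in Lemma~\ref{split} such that $b_1\ge b_2\ge\cdots$ and this image is spanned by $\bar x_1,\dots,\bar x_j$. Write $\varphi x_i=\sum_l a_{li}x_l$. By Lemma~\ref{valuation} we have $\ord_pa_{li}\ge\lambda+b_i-b_l$. A minor with columns $1,\dots,j$ and rows in a set $I$ therefore has valuation at least
\[
j\lambda+(b_1+\dots+b_j)-\sum_{l\in I}b_l\;\ge\;j\lambda.
\]
Let $y_0$ generate the top exterior power of $M\cap V_{<\lambda}$, so that $\varphi y_0\in p^{\nu(k_0)}Cy_0$. The product $y=y_0\wedge x_1\wedge\dots\wedge x_j$ is a well-defined element of $\bigwedge^kM$ whose reduction generates $\bigwedge^kW_k$. Since $\nu(k)=\nu(k_0)+j\lambda$, we obtain
\[
\varphi y\in p^{\lceil\nu(k)\rceil}\textstyle\bigwedge^kM.
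\]
Expand $y=\sum_Ic_Iu_I$ in the exterior products of the basis from (c). The last inclusion says that $\ord_pc_I+\mu_I\ge\nu(k)$ for all $I$. Hence $c_I$ vanishes modulo $p$ whenever $\mu_I<\nu(k)$, and so $t(W_k)\ge\nu(k)$.
\end{proof}

\section{The general codimension theorem}\label{sec:codim}

Here we prove Theorem~\ref{main2}. Extend a flag in a fibre of $H$ by $W_0=0$ and $W_{N-k}=W_k^\perp$. Its \emph{position} is the sequence $w=(w_1,\dots,w_N)$ with $w_k=t(W_k)-t(W_{k-1})$. This is a rearrangement of the Hodge weights with $w_k+w_{N+1-k}=n$.

We index the positive roots of $G$ in the usual way by the pairs $\alpha=(i,j)$ with $i<j$ and $i+j\le N+1$, where equality is excluded in the orthogonal case. Put $\langle\alpha,w\rangle=w_i-w_j$ and
\[
c(w)=\#\{\alpha>0:\langle\alpha,w\rangle\ge1\},\qquad c_1(w)=\#\{\alpha>0:\langle\alpha,w\rangle=1\}.
\]

\begin{lemma}\label{count}
Suppose a flag of position $w$ satisfies $t(W_k)\ge\nu(k)$ for all $k\le r$, and that $c(w)=c_1(w)$. Then $c(w)\ge\ell(\nu)-\delta(\nu)$ and $\delta(\nu)\le2$.
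\end{lemma}

\begin{proof}
Put $\Delta_k=t(W_k)-\mu(k)$. This is an integer, so $\Delta_k\ge\lceil\nu(k)-\mu(k)\rceil$. The sum $\sum_{\alpha>0}|\langle\alpha,w\rangle|$ is the same for all positions, and $\langle\alpha,\mu\rangle\le0$ for all $\alpha>0$. Hence
\[
c(w)=\sum_{\alpha>0}\max(\langle\alpha,w\rangle,0)=\frac12\sum_{\alpha>0}\langle\alpha,w-\mu\rangle=\Delta_1+\dots+\Delta_{r-1}+\eta\Delta_r,
\]
where $\eta=1,\frac12,0$ for $G$ of type $C,B,D$ respectively. This proves the first inequality.

Let $n$ be even. The weight $n/2$ occurs, since otherwise $F^{n/2}$ would be a proper non-zero horizontal subbundle over $\C$, contrary to big monodromy. So $w_j=n/2$ for some $j>r$, and our hypothesis gives $w_i\le n/2+1$ for all $i\le r$. If equality held for two indices $i<i'\le r$, the root $(i,N+1-i')$ would take the value $2$. It follows that
\[
\delta(\nu)\le\Delta_r=2\sum_{i\le r}\max(w_i-n/2,0)\le2.\qedhere
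\]
\end{proof}

We now work over $\C$. Let $\widetilde S$ be the universal cover of $S(\C)$ and let $\Phi:\widetilde S\to\check D$ be the period map to the compact dual, which is a flag variety of $G$. A flat flag on $\widetilde S$ determines a Borel subgroup $B\subset G_\C$. By the Bruhat decomposition, the filtrations in $\check D$ for which this flag has a given position $w$ form one $B$-orbit $Y_w$.

\begin{lemma}\label{griffiths}
The orbit $Y_w$ has codimension $c(w)$ in $\check D$. Every irreducible component of $\Phi^{-1}(\overline{Y_w})$ which meets $\Phi^{-1}(Y_w)$ has codimension at most $c_1(w)$ in $\widetilde S$.
\end{lemma}

\begin{proof}
Let $F\in Y_w$. A maximal torus of $B$ which fixes $F$ gives a grading $\g=\bigoplus\g^a$ of the Lie algebra of $G$, in which the root space of $\alpha$ has degree $\langle\alpha,w\rangle$. The stabilizer of $F$ has Lie algebra $\g^{\ge0}$. The normal space to $Y_w$ at $F$ is the sum of the negative root spaces in $\g^{<0}$, so it has dimension $c(w)$. In the same way, ${\rm Lie}(B)\cap\g^{-1}$ has codimension $c_1(w)$ in $\g^{-1}$.

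Choose a point $s$ of the given component which lies on no other component and has $F=\Phi(s)\in Y_w$. Near $s$ write $\Phi=gF$, where $g$ is holomorphic with values in $\exp\g^{<0}$ and $g(s)=1$. Let $\xi$ be the component of $\log g$ in $\g^{-1}$. Griffiths transversality says that $g^{-1}dg$ takes values in $\g^{-1}$, and hence
\[
g^{-1}dg=d\xi.
\]
The condition $\xi\in{\rm Lie}(B)$ consists of $c_1(w)$ equations. Along any holomorphic arc through $s$ on which they hold we have $g^{-1}dg\in{\rm Lie}(B)$, and therefore $g\in B$. So the germ at $s$ defined by these equations is contained in $\Phi^{-1}(Y_w)$.
\end{proof}

We use the following case of the Ax--Schanuel theorem of Bakker and Tsimerman \cite[Theorem~1.1]{BT}. \emph{Let $Y\subset\check D$ be an irreducible closed subvariety. If an irreducible component of $\Phi^{-1}(Y)$ has codimension smaller than $\codim Y$, then its image in $S(\C)$ lies in a proper weak Mumford--Tate subvariety.} Such a subvariety is the locus where the periods lie, up to monodromy, in an orbit $G'(\mathbb R)h$. Here $h$ is a Hodge structure and $G'$ is a normal $\Q$-subgroup of its Mumford--Tate group.

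\begin{lemma}\label{typical}
Let $L\subset\widetilde S$ be a connected locally closed complex submanifold which contains a Hodge generic point and has $\codim L<\tau$. If a flat flag has constant position $w$ along $L$, then $c_1(w)=c(w)\le\codim L$.
\end{lemma}

\begin{proof}
Let $L'$ be an irreducible component of $\Phi^{-1}(\overline{Y_w})$ containing $L$. By Lemma~\ref{griffiths} we have $\codim L'\le\min(c_1(w),\codim L)$. If the conclusion fails, this is smaller than $c(w)$. The image of $L'$ then lies in a proper weak Mumford--Tate subvariety, defined by an orbit $G'(\mathbb R)h$.

The Mumford--Tate group of every point of this orbit is contained in that of $h$. One of these points is Hodge generic, so $G$ normalizes $G'$. Thus $G'$ contains $G$ or consists of scalars. The first case is excluded because the subvariety is proper. In the second case $\Phi$ is constant on $L'$. But the fibres of $\Phi$ have codimension $\tau>\codim L'$.
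\end{proof}

The next proposition carries this conclusion to characteristic $p$. We recall that the points which are not Hodge generic form a countable union of closed analytic subsets of $\widetilde S$. So if an irreducible subvariety of $S_\C$ has one Hodge generic point, then such points are dense in it.

\begin{proposition}\label{transfer}
There is a closed subset $\Sigma\subset S$, with no Hodge generic point in $\Sigma(\C)$, such that the following holds for all large $p$. Let $Z\subset S_\F$ be irreducible with $Z\not\subset\Sigma$ and $\codim Z<\tau$. Let $E$ be a separable closure of its function field and let $w$ be the position of a horizontal flag in $H_E$. Then $c_1(w)=c(w)\le\codim Z$.
\end{proposition}

\begin{proof}
Let $\pi:\mathcal B\to S$ be the bundle of flags in $H$. The connection gives an integrable subbundle $\mathcal F\subset T_{\mathcal B/R}$ which maps isomorphically to $\pi^*T_{S/R}$. Partition the generic fibre of $\mathcal B$ into finitely many smooth locally closed subvarieties $\mathcal V$, on each of which the position is constant and the map
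\[
T_{\mathcal V}\longrightarrow (T_{\mathcal B}/\mathcal F)|_{\mathcal V}
\]
has constant rank. This is possible by Noetherian induction. After inverting finitely many primes we obtain a partition of $\mathcal B$ into smooth $R$-schemes $\mathcal V$ with the same properties. Let $\Sigma$ be the union of the closures of those images $\pi(\mathcal V)$ which have no Hodge generic complex point. By the remark above, $\Sigma(\C)$ has no such point either.

The given flag is an $E$-point of one of the $\mathcal V$. Each $\F$-derivation of $E$ gives a tangent vector to $\mathcal V$ at this point, and this vector lies in $\mathcal F$ because the flag is horizontal. These vectors project onto the tangent space of $Z$, since $E$ is separable over its function field. So the vector bundle $T_{\mathcal V/R}\cap\mathcal F$ has rank at least $\dim Z$.

As $Z\not\subset\Sigma$, some point of $\mathcal V(\C)$ lies over a Hodge generic point. The distribution $T_{\mathcal V}\cap\mathcal F$ on $\mathcal V(\C)$ is involutive, being the intersection of two involutive ones. A small integral manifold through our point projects isomorphically to a submanifold $L\subset S(\C)$ with $\codim L\le\codim Z$. It defines a flat flag of position $w$ along $L$. Now lift $L$ to $\widetilde S$ and apply Lemma~\ref{typical}.
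\end{proof}

The upper bound for the codimension comes from Yang's refinement \cite{Ya} of the purity theorem of \cite{JO}. \emph{Given an $F$-crystal on an irreducible variety and a vertex of its generic Newton polygon, the locus where the Newton polygon does not pass through this vertex is empty or closed of pure codimension one.} The following consequence, and its use for closures at the end of Section~\ref{sec:hyp}, are standard for Shimura varieties, see \cite{Vi}.

\begin{lemma}\label{purity}
For admissible $\nu$, every irreducible component $Z$ of $S_{\ge\nu}$ has codimension at most $\ell(\nu)$.
\end{lemma}

\begin{proof}
We construct irreducible closed sets $S_\F=Z_0\supset Z_1\supset\cdots$ containing $Z$, with $\codim Z_j=j$. Let $\nu'$ be the generic polygon of $Z_j$. If $\nu'\ge\nu$, then $Z_j=Z$ and we stop. Otherwise some vertex $(k,y)$ of $\nu'$ has $y<\nu(k)$, because $\nu-\nu'$ is convex on each segment of $\nu'$. By symmetry we may take $k\le r$. The locus in $Z_j$ where the polygon passes strictly above $(k,y)$ contains $Z$, and we let $Z_{j+1}$ be a component of it containing $Z$. The points $(k,y)$ used in this process are distinct, and each is counted by $\ell(\nu)$.
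\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Take $\Sigma$ from Proposition~\ref{transfer}. The closure of $Z$ is a component of $S_{\ge\nu}$, so Lemma~\ref{purity} gives the upper bound. Let $w$ be the position of the flag constructed in Proposition~\ref{flag}. By Proposition~\ref{transfer} we have $c_1(w)=c(w)\le\codim Z$. Lemma~\ref{count} now gives $\delta(\nu)\le2$ and the lower bound.
\end{proof}

\section{The hypersurface case}\label{sec:hyp}

It remains to prove Corollary~\ref{supersingular} and Theorem~\ref{main1}. From now on $n\ge2$ is fixed, $d\ge5$, and $S$ is the space of smooth forms of degree $d$. This family has big monodromy \cite{Be}.

Let $P=\C[x_0,\dots,x_{n+1}]$. For $f\in S(\C)$ let $J$ be the Jacobian ideal and put $A=P/J$. Write $e_0=d-n-2$ and $s_0=(n+2)(d-2)$. We recall the following from \cite[Chapter 6]{Vo}. The Hilbert series of $A$ is $(1+t+\dots+t^{d-2})^{n+2}$, which is symmetric and unimodal, and the pairings $A_e\times A_{s_0-e}\to A_{s_0}$ are perfect. There are isomorphisms $H^{n-q,q}_{\rm prim}\cong A_{e_0+qd}$ under which the differential of the period map sends $v\in P_d$ to the operator $\theta(v)$ of multiplication by $v$. In particular the differential has constant rank
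\[
\tau=\dim A_d=\dim S_\C-(n+2)^2,
\]
and Theorem~\ref{main2} applies.

\begin{proof}[Proof of Corollary~\ref{supersingular}]
Let $\nu$ be the supersingular polygon. For even $n$ we have $s_0/2-d\ge1$, so $\delta(\nu)\ge\dim A_{s_0/2-d}\ge n+2>2$. For odd $n$ we have $s_0\ge3d$, so $\ell(\nu)\ge r\ge\dim A_{(s_0-d)/2}\ge\tau$. In both cases Theorem~\ref{main2} shows that a component of $S_\nu$ which is not contained in $\Sigma$ has dimension at most $(n+2)^2$. It is stable under ${\rm GL}_{n+2}$, which acts with finite stabilizers \cite{MM}, so it is a single orbit.
\end{proof}

Our next aim is to show that the codimension of $\Sigma$ tends to infinity with $d$. We use a theorem of Green \cite{Gr}: \emph{if $V\subset P_e$ has no base points and has codimension $c$, then $V\cdot P_s=P_{e+s}$ for all $s\ge c$.} The proof of the next lemma is a variant of the symmetrizer argument of Donagi and Green \cite{DG}.

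\begin{lemma}\label{irreducible}
Given $c$, the following holds for all large $d$. Let $f\in S(\C)$ and let $V\subset P_d$ be a subspace of codimension at most $c$ containing $J_d$. Let $\s\subset{\rm End}(H_f)$ be a semisimple Lie algebra which contains $\theta(V)$ and is normalized by the Hodge grading. Then $\s$ acts irreducibly.
\end{lemma}

\begin{proof}
The commutant of $\s$ is a graded semisimple algebra. Its pieces of opposite degrees are dual under the trace form. So it suffices to show that a homogeneous endomorphism $\phi$ of $\bigoplus_qA_{e_0+qd}$ which commutes with $\theta(V)$ and does not increase $q$ is scalar. By Green's theorem $A_{e_0}=P_{e_0}$ generates this module under $\theta(V)$. If $\phi$ decreases $q$, it kills $A_{e_0}$ and hence vanishes.

Suppose that $\phi$ preserves $q$. The space $V_1=\{u\in P_{d-1}:uP_1\subset V\}$ contains $J_{d-1}$ and has codimension at most $s=(n+2)c$. For $u\in V_1$ and $g\in P_{e_0-1}$ we have
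\[
ux_i\,\phi(x_jg)=\phi(ux_ix_jg)=ux_j\,\phi(x_ig).
\]
Thus $x_i\phi(x_jg)-x_j\phi(x_ig)$ is annihilated by $V_1$, and by Green's theorem also by $A_{d-1+s}$. For large $d$ we have $e_0+d+s\le s_0$, so by duality this element vanishes in $A_{e_0+1}=P_{e_0+1}$. It follows that the rational function $\phi(y)/y$ is the same for all monomials $y$ of degree $e_0$. Its denominator divides both $x_0^{e_0}$ and $x_1^{e_0}$, so it is constant. Hence $\phi$ is scalar on $A_{e_0}$, and therefore everywhere.
\end{proof}

\begin{lemma}\label{unipotent}
Given $c$, there is a number $\kappa$ such that the following holds for all large $d$. Let $T\subset S_\C$ be an irreducible closed subvariety of codimension at most $c$, stable under scaling. Then the monodromy group over the smooth locus of $T$ contains a unipotent element $\gamma\ne1$ with ${\rm rank}(\gamma-1)\le\kappa$.
\end{lemma}

\begin{proof}
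Fix $c+1$ points of $\PP^{n+1}$ and let $L\subset P_d$ be the space of forms with multiplicity at least three at each of them. The closure $\overline T\subset P_d$ is a cone, so $\overline T\cap L$ has a component $T'$ of codimension at most $c$ in $L$. Let $f_0$ be a general point of $T'$ and let $X_0$ be its hypersurface. For large $d$ the cubic terms at the chosen points can be prescribed independently. The forms for which all these cubics are singular thus have codimension $c+1$ in $L$. Hence $X_0$ has a triple point whose projectivized tangent cone is a smooth cubic $Y\subset\PP^n$.

The codimension of $T'$ in $P_d$ is at most a number $e$ independent of $d$. For large $d$, the forms with $e+1$ distinct singular points have codimension at least $e+1$. So $X_0$ has at most $e$ singular points. Next, having Milnor number greater than $j$ is a closed condition on the $(j+1)$-jet of a germ. Its codimension tends to infinity with $j$, by a classical argument of Tougeron. Indeed, otherwise some irreducible component would persist for all $j$, whereas every jet extends to a germ with finite Milnor number. Choose $j$ such that this codimension exceeds $e+n+1$. For $d>j$, all Milnor numbers of $X_0$ are then at most $j$, and their sum is at most $\kappa=ej$.

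Take a holomorphic disc in $\overline T$ centred at $f_0$ whose other points are smooth points of $T$. Let $\gamma$ be a unipotent power of its monodromy. As the singularities of $X_0$ are isolated, the specialization map $H^n(X_0)\to H^n_{\lim}$ is injective and its cokernel has dimension at most $\kappa$. It is a morphism of mixed Hodge structures and its image is fixed by $\gamma$, see \cite[Chapters 11 and 12]{PS}. So ${\rm rank}(\gamma-1)\le\kappa$.

If $\gamma=1$, then $H^n_{\lim}$ and hence $H^n(X_0)$ are pure of weight $n$. Let $X_0'$ be the blow-up of $X_0$ at the triple point. There is an exact sequence
\[
H^{n-1}(X_0')\to H^{n-1}(Y)\to H^n(X_0).
\]
Now $X_0'$ is an ample divisor in the blow-up of $\PP^{n+1}$. By the Lefschetz hyperplane theorem, the image of the first map comes from $H^{n-1}(\PP^n)$. So the primitive cohomology of $Y$, which is non-zero and of weight $n-1$, injects into $H^n(X_0)$. This shows that $\gamma\ne1$.
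\end{proof}

\begin{proposition}\label{generic}
Given $c$, for all large $d$ every irreducible closed subvariety $T\subset S_\C$ of codimension at most $c$ contains a Hodge generic point.
\end{proposition}

\begin{proof}
We may replace $T$ by the closure of ${\rm GL}_{n+2}\cdot T$. Let $f$ be a very general point of $T$, let $V\supset J_d$ be the tangent space of $T$ at $f$, and let $\h$ be the complex Lie algebra of the derived Mumford--Tate group at $f$. The Hodge tensors at $f$ remain Hodge along $T$, so $\theta(V)\subset\h$. By Lemma~\ref{irreducible}, the algebra $\h$ acts irreducibly. A subgroup of finite index of the monodromy group over the smooth locus of $T$ lies in the Mumford--Tate group \cite[Proposition 7.5]{De}. By Lemma~\ref{unipotent}, therefore, $\h$ contains a non-zero nilpotent element of rank at most $\kappa$.

Let $\s$ be a simple ideal of $\h$ in which this element has a non-zero component. The closure of its adjoint orbit contains a highest root vector $x$ of $\s$, so $x$ also has rank at most $\kappa$. Write $\h=\s\oplus\s'$ and correspondingly $H_f=H_1\otimes H_2$. The rank of $x$ is a multiple of $\dim H_2$, and so $\dim\s'\le\kappa^2$. The space $\{v\in V:\theta(v)\in\s\}$ contains $J_d$ and has codimension at most $c+\kappa^2$ in $P_d$. A second application of Lemma~\ref{irreducible} shows that $\s$ itself acts irreducibly.

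Let $l$ be the rank of $\s$, let $\omega$ be the highest weight of $H_f$, and let $\rho$ be half the sum of the positive roots. Normalize the invariant form so that long roots have square length $2$. The coroot $x^\vee$ attached to $x$ has at most $2\kappa$ non-zero eigenvalues on $H_f$, each of absolute value at most $\kappa$. Taking the trace of the Casimir operator we find
\[
\frac{2N(\omega,\omega+2\rho)}{\dim\s}={\rm tr}\big((x^\vee)^2\big)\le2\kappa^3.
\]
At least $l$ positive roots involve any given simple root, so $(\omega,2\rho)\ge l/3$. Also $\dim\s\le4l^2$ for every simple Lie algebra. Hence $N\le12\kappa^3l$.

Since $N$ tends to infinity with $d$, so does $l$. For large $d$ the algebra $\s$ is therefore classical of large rank, and $N<l(l+1)/2$. By Weyl's dimension formula, the only non-trivial irreducible representations of such a small dimension are the standard one and its dual. As $\s$ preserves $Q$, it is the whole Lie algebra of $G$.
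\end{proof}

We now construct a hypersurface which is far from ordinary at every vertex of $\mu$. For $0\le i\le n-1$ let $k_i$ be the number of Hodge weights which are at most $i$. For $d\ge n+2$ these are the abscissae of the inner vertices of $\mu$.

\begin{lemma}\label{deep}
Given $c$, for all large $d$ and all $p>d$ there is a smooth hypersurface over $\F$ whose Newton polygon $\nu^0$ satisfies $\nu^0(k_i)\ge\mu(k_i)+c$ for all $i$.
\end{lemma}

\begin{proof}
We take the hypersurface
\[
X:\quad g(x_0,x_1)=y_1^d+\dots+y_n^d,
\]
where $g$ is a squarefree binary form of degree $d$. If $d\nmid2(p-1)$, any such $g$ will do. If $e=2(p-1)/d$ is an integer, we require that
\[
h(g):=\text{coefficient of }(x_0x_1)^{p-1}\text{ in }g^e
\]
vanishes. This is possible for the following reason. The polynomial $h$ is homogeneous of positive degree. It takes the value $1$ at $(x_0x_1)^{d/2}$ for even $d$, and the value $\binom e{e/2}\ne0$ at $(x_0x_1)^{(d-1)/2}(x_0+x_1)$ for odd $d$. These forms lie on the discriminant, which is an irreducible hypersurface. So the hypersurface $h=0$ is not contained in the discriminant.

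By symmetry it suffices to treat $0\le i\le n-2$. For an $F$-crystal $M$ over $\F$ with polygons $\nu_M$ and $\mu_M$ put
\[
\epsilon(M)=\min_k\big(\nu_M(k)-(i+\tfrac12)k\big)-\min_k\big(\mu_M(k)-(i+\tfrac12)k\big).
\]
This number lies in $\frac12\Z_{\ge0}$ and is additive in direct sums. It vanishes only if $\nu_M$ meets $\mu_M$ at the point separating the weights $\le i$ from the others. For the primitive cohomology $M$ of $X$ we have $\epsilon(M)\le\nu^0(k_i)-\mu(k_i)$. So it suffices to decompose $M$ into summands, at least $2c$ of which have $\epsilon>0$.

Multiplication of the $y_j$ by $d$-th roots of unity decomposes $M$ into eigenspaces $M_\ba$, where $\ba\in\{1,\dots,d-1\}^n$. Frobenius maps $M_\ba$ to $M_{p\ba}$, with indices read modulo $d$. Write $a_1+\dots+a_n=ld+b$ with $0\le b<d$. The Hodge weights of $M_\ba$ can be read off from the Jacobian ring of a lift of $X$ to characteristic zero, in which the eigenspace consists of the products of $\prod_j y_j^{a_j-1}$ with forms in $x_0,x_1$. They are
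\begin{equation}\label{weights}
n-l\ \text{ with multiplicity }d-1-b,\qquad n-l-1\ \text{ with multiplicity }\max(b-1,0).
\end{equation}
Let $\mathcal I$ be the set of $\ba$ with $l=n-1-i$ and $b=2$. By \eqref{weights}, these are precisely the $\ba$ for which $M_\ba$ has exactly one weight $\le i$. Since $1\le n-1-i\le n-1$, the size of $\mathcal I$ tends to infinity with $d$. An orbit $O$ of multiplication by $p$ contains at most two elements of $\mathcal I$, because $2u\equiv2\pmod d$ has at most two solutions. It remains to show that $M_O=\bigoplus_{\ba\in O}M_\ba$ has $\epsilon(M_O)>0$ whenever $O$ meets $\mathcal I$.

Suppose that $\epsilon(M_O)=0$. The Newton--Hodge decomposition \cite[Theorem 1.6.1]{K79} gives $M_O=M'\oplus M''$, where $M'\ne0$ has all weights and slopes $\le i$ and $M''$ has all weights and slopes $\ge i+1$. This decomposition respects the eigenspaces. Frobenius permutes the eigenspaces of $M'[1/p]$ transitively, so all of them have rank one. Hence $O\subset\mathcal I$. In particular $d\mid2(p-1)$, and so $h(g)=0$.

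We now use the product construction of Shioda and Katsura \cite{SK}. Let $Y_1$ be the curve $u^d=g(x_0,x_1)$ and let $Y_2$ be the Fermat hypersurface $v^d=y_1^d+\dots+y_n^d$. The open set $g\ne0$ of $X$ is the quotient of $\{g=1\}\times\{\sum y_j^d=1\}$ by the scalar action of the $d$-th roots of unity. Its complement is a union of cones, and scaling all the $y_j$ by the same root of unity acts trivially on its cohomology. Scalars also fix the points at infinity of $Y_1$ and $Y_2$. So the boundaries do not contribute to eigenspaces with $b\ne0$. The K\"unneth formula gives an isomorphism of $F$-isocrystals
\[
M_O[1/p]\;\cong\;H^1(Y_1)_2\otimes\bigoplus_{\ba\in O}H^{n-1}(Y_2)_\ba,
\]
where the subscript $2$ denotes the eigenspace on which $u\mapsto\zeta u$ acts by $\zeta^2$.

For $\ba\in\mathcal I$ the space $H^{n-1}(Y_2)_\ba$ has rank one and Hodge weight $i$. Thus the second factor has the single slope $i$. The space $H^1(Y_1,\mathcal O)_2$ is spanned by the \v Cech class of $u^2/(x_0x_1)$. Frobenius sends it to the class of $u^2g^e/(x_0x_1)^p$, which is $h(g)$ times the original class and hence zero. So the first factor has only positive slopes. All slopes of $M_O$ therefore exceed $i$, which contradicts $M'\ne0$.
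\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Take $d$ so large that Proposition~\ref{generic} holds with $c=m$, that Lemma~\ref{deep} holds with $c=(2n+1)m$, and that $\tau>m$. For even $n$ we also require $h^{n/2,n/2}_{\rm prim}\ge2m+2$. Then $\Sigma_\C$ has codimension greater than $m$, and so does $\Sigma_\F$ for large $p$. Hence Theorem~\ref{main2} applies to every component $Z$ of a stratum $S_\nu$ with $\codim Z\le m$.

For such a component $\delta(\nu)=0$. Indeed, let $n$ be even. The function $\nu(k)-kn/2$ is minimal at $k=r$, so $\nu-\mu\ge\delta(\nu)$ along the whole middle segment of $\mu$. If $\delta(\nu)\ge1$, this gives $\ell(\nu)-\delta(\nu)\ge m+1$, contrary to Theorem~\ref{main2}. We conclude that
\begin{equation}\label{exact}
\codim Z=\ell(\nu)\quad\text{for every component $Z$ of a stratum $S_\nu$ with }\codim Z\le m.
\end{equation}
This proves (iii).

Now let $\nu$ be admissible with $\ell(\nu)\le m$. We claim that $\nu^0\ge\nu$, so that $S_{\ge\nu}$ is not empty. The function $\nu-\mu$ is at most $m$, and it is positive at no more than $2m$ integers. It is convex on each segment of $\mu$. So if it is positive at an integer $k$, it stays positive between $k$ and one end of the segment. That end is one of the $k_i$, and $|k-k_i|<2m$. All slopes lie in $[0,n]$, and therefore
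\[
\nu^0(k)-\mu(k)\;\ge\;(2n+1)m-2mn\;=\;m\;\ge\;\nu(k)-\mu(k).
\]
This proves the claim.

Let $Z$ be any irreducible component of $S_{\ge\nu}$ and let $\nu'\ge\nu$ be its generic polygon. By Lemma~\ref{purity} we have $\codim Z\le\ell(\nu)\le m$. As $Z\cap S_{\nu'}$ is a component of $S_{\nu'}$, equation~\eqref{exact} gives $\ell(\nu')=\codim Z\le\ell(\nu)$. If $\nu'\ne\nu$, some vertex of $\nu$ with abscissa at most $r$ lies strictly below $\nu'$. This lattice point is counted by $\ell(\nu')$ but not by $\ell(\nu)$, so that $\ell(\nu')>\ell(\nu)$. Hence $\nu'=\nu$. Thus $S_\nu$ is dense in the non-empty set $S_{\ge\nu}$, and all its components have codimension $\ell(\nu)$. This proves (i) and (ii).
\end{proof}

\begin{thebibliography}{BGHM}

\bibitem[Ar]{Ar} M. Artin, \emph{Supersingular K3 surfaces}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974).

\bibitem[BT]{BT} B. Bakker, J. Tsimerman, \emph{The Ax--Schanuel conjecture for variations of Hodge structures}, Invent. Math. 217 (2019).

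\bibitem[BKU]{BKU} G. Baldi, B. Klingler, E. Ullmo, \emph{On the distribution of the Hodge locus}, Invent. Math. 235 (2024).

\bibitem[BGHM]{BGHM} R. Batubara, J. J. Garzella, Y. Huang, M. Mellberg, \emph{Newton strata realization for hypersurfaces via explicit $p$-adic cohomology}, arXiv:2602.24155.

\bibitem[Be]{Be} A. Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, in: Lecture Notes in Math. 1194, Springer, 1986.

\bibitem[BO]{BO} P. Berthelot, A. Ogus, \emph{Notes on crystalline cohomology}, Princeton University Press, 1978.

\bibitem[Ch]{Ch} C.-L. Chai, \emph{Newton polygons as lattice points}, Amer. J. Math. 122 (2000).

\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil pour les surfaces K3}, Invent. Math. 15 (1972).

\bibitem[DG]{DG} R. Donagi, M. Green, \emph{A new proof of the symmetrizer lemma and a stronger weak Torelli theorem for projective hypersurfaces}, J. Differential Geom. 20 (1984).

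\bibitem[Fo]{Fo} J.-M. Fontaine, \emph{Repr\'esentations $p$-adiques des corps locaux I}, in: The Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem[GK]{GK} G. van der Geer, T. Katsura, \emph{On the height of Calabi--Yau varieties in positive characteristic}, Doc. Math. 8 (2003).

\bibitem[Gr]{Gr} M. Green, \emph{A new proof of the explicit Noether--Lefschetz theorem}, J. Differential Geom. 27 (1988).

\bibitem[HP]{HP} B. Howard, G. Pappas, \emph{Rapoport--Zink spaces for spinor groups}, Compositio Math. 153 (2017).

\bibitem[Il]{Il} L. Illusie, \emph{Ordinarit\'e des intersections compl\`etes g\'en\'erales}, in: The Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem[JO]{JO} A. J. de Jong, F. Oort, \emph{Purity of the stratification by Newton polygons}, J. Amer. Math. Soc. 13 (2000).

\bibitem[K70]{K70} N. Katz, \emph{Nilpotent connections and the monodromy theorem}, Publ. Math. IH\'ES 39 (1970).

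\bibitem[K79]{K79} N. Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque 63 (1979).

\bibitem[Ke]{Ke} K. Kedlaya, \emph{Notes on isocrystals}, J. Number Theory 237 (2022).

\bibitem[Ko]{Ko} N. Koblitz, \emph{$p$-adic variation of the zeta-function over families of varieties defined over finite fields}, Compositio Math. 31 (1975).

\bibitem[LV]{LV} B. Lawrence, A. Venkatesh, \emph{Diophantine problems and $p$-adic period mappings}, Invent. Math. 221 (2020).

\bibitem[MM]{MM} H. Matsumura, P. Monsky, \emph{On the automorphisms of hypersurfaces}, J. Math. Kyoto Univ. 3 (1964).

\bibitem[Ma]{Ma} B. Mazur, \emph{Frobenius and the Hodge filtration}, Bull. Amer. Math. Soc. 78 (1972).

\bibitem[Oo]{Oo} F. Oort, \emph{Newton polygon strata in the moduli space of abelian varieties}, in: Moduli of abelian varieties, Progr. Math. 195, Birkh\"auser, 2001.

\bibitem[PS]{PS} C. Peters, J. Steenbrink, \emph{Mixed Hodge structures}, Springer, 2008.

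\bibitem[SK]{SK} T. Shioda, T. Katsura, \emph{On Fermat varieties}, T\^ohoku Math. J. 31 (1979).

\bibitem[Ur]{Ur} D. Urbanik, \emph{Algebraic cycle loci at the integral level}, arXiv:2206.11389.

\bibitem[UY]{UY} D. Urbanik, Z. Yang, \emph{Special loci in the moduli of curves}, arXiv:2610.08382.

\bibitem[Vi]{Vi} E. Viehmann, \emph{On the geometry of the Newton stratification}, in: Shimura varieties, London Math. Soc. Lecture Note Ser. 457, 2020.

\bibitem[Vo]{Vo} C. Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

\bibitem[Ya]{Ya} Y. Yang, \emph{An improvement of de Jong--Oort's purity theorem}, M\"unster J. Math. 4 (2011).

\end{thebibliography}

\end{document}
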